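\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathbb{M}}
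\newcommand{\TT}{\mathsf{T}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dlog}{d\!\log}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title[Griffiths groups of CM abelian varieties]{Diagonal cycles and Griffiths groups of CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g\ge 3$ with complex multiplication, not isogenous to a power of an elliptic curve. We prove that its Griffiths group has infinite rank in every codimension from $2$ to $g-1$. We obtain the same result for the middle Griffiths group of Fermat hypersurfaces of odd dimension at least $3$ and degree $5$ or at least $7$. The cycles come from twisted diagonals on triple products of Shimura curves, and are detected by a reciprocity law modulo $p$.

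\medskip\noindent
{\bf\em R\'esum\'e}. ---
Soit $A$ une vari\'et\'e ab\'elienne de dimension $g\ge3$ \`a multiplication complexe, non isog\`ene \`a une puissance d'une courbe elliptique. Nous montrons que son groupe de Griffiths est de rang infini en toute codimension comprise entre $2$ et $g-1$. Il en va de m\^eme du groupe de Griffiths m\'edian des hypersurfaces de Fermat de dimension impaire au moins $3$ et de degr\'e $5$ ou au moins $7$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article constructs infinitely many independent algebraic cycles on abelian varieties with complex multiplication and on Fermat hypersurfaces. For a smooth projective variety $Y$ over $\bar\Q$, let $\Griff^i(Y)$ be the group of homologically trivial cycles of codimension $i$ modulo algebraic equivalence. We prove that $\Griff^i(Y)\otimes\Q$ is infinite-dimensional in the following two cases.
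\begin{itemize}
\item $Y$ is a CM abelian variety of dimension $g\ge3$ that is not isogenous to a power of an elliptic curve, and $2\le i\le g-1$ (Corollary \ref{cor:abelian}). This covers every simple CM abelian variety of dimension at least $3$.
\item $Y$ is the Fermat hypersurface of dimension $2i-1\ge3$ and degree $m\ge5$, with $m\ne6$ (Corollary \ref{cor:fermat}).
\end{itemize}
The same then holds over $\C$. Both statements are instances of Theorem \ref{thm:main}, which concerns the irreducible pieces of the cohomology $H^1\otimes H^1\otimes H^1$ of three CM abelian varieties in which all four Hodge types occur.

Bloch's conjecture \cite{Bl} (see also \cite{BST}) ties the rank of a Griffiths group over a number field to the central vanishing of the $L$-function of the part of $H^{2i-1}$ that does not come from curves. In our cases this is a product of Hecke $L$-functions, which have infinitely many self-dual twists of root number $-1$. Infinite rank over $\bar\Q$ is therefore expected, and the problem is to find the cycles.

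The argument runs as follows. Section \ref{sec:background} fixes notation. In \S\ref{sec:products} we attach to three CM abelian varieties $A_1,A_2,A_3$ a Shimura curve $X$ over a totally real field, together with differentials $\eta_1,\eta_2$ pulled back from $A_1,A_2$. They are chosen so that $\eta_1\eta_2$ has a non-zero component along a CM form of weight four related to $A_3$.

For each large split prime $p$, \S\ref{sec:classes} introduces a twisted diagonal cycle of level $p$ and its Galois cohomology class $\kappa$. Along \S\ref{sec:weightfour} we specialise $\kappa$ modulo $p$ to weight four, where our CM form is congruent to a weight two form whose abelian variety is a ramified twist of the one attached to $A_3$.

The reciprocity law of \S\ref{sec:reciprocity} (Theorem \ref{thm:reciprocity}) recovers $\eta_1\eta_2$ modulo $p$ from this specialisation, up to a Hecke operator. In \S\ref{sec:griffiths} we deduce that the Griffiths group contains an eigenvector for a Galois character ramified at $p$, and we let $p$ vary.

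Earlier proofs of infinite rank are mostly of two kinds. The first uses a very general member of a family: quintic and other Calabi--Yau threefolds \cite{Cl,Vo}, abelian threefolds \cite{No,Ba}, abelian fivefolds \cite{Fak}. The second works over $\bar\Q$ with cycles that sit in the fibres of a family or move in one. It covers Kuga--Sato varieties and their variants \cite{Sc1,BDLP,Li}, the cube of the Fermat cubic curve \cite{Sc2,Sca}, and, in recent work of Shnidman and Sweeting \cite{SS}, the cubes of many non-CM elliptic curves. Specialisation from the full moduli space cannot give our results by means of Abel--Jacobi maps. Indeed, normal functions are torsion for the very general abelian variety of dimension at least $4$ (see \cite{KK}) and for the very general threefold hypersurface of degree at least $6$ \cite{Gr}. Individual classes of infinite order were found on some CM Jacobians in \cite{Bl,Ki}, following \cite{Ha}. We know of no earlier proof of infinite rank for a simple CM abelian variety, or for a Fermat threefold of prime degree.

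Several ingredients are borrowed. Our cycle is the analogue for Shimura curves of the twisted diagonal of level $p$ of Darmon and Rotger \cite{DR2}, itself a variant of the cycle of \cite{GS}. Relating such classes to triple product periods of unbalanced weight is the subject of \cite{DR1,DR2}, and their decomposition for theta series appears in \cite{CD}. Our reciprocity law is proved directly, without $p$-adic families or syntomic cohomology, in the spirit of Kato's explicit reciprocity laws \cite{Ka}. Distinguishing cycles by their fields of definition goes back to Schoen and Nori \cite{Sc1,No}. The method does not reach powers of CM elliptic curves, for the reason given in Remark \ref{rem:limits}.

\section{Background}\label{sec:background}

\subsection{Basic notations}
Number fields are subfields of $\bar\Q\subset\C$, and $G_k=\Gal(\bar\Q/k)$. Varieties are smooth and projective, possibly disconnected, and $\bar Y$ denotes the base change of $Y$ to $\bar\Q$. \'Etale cohomology over a non-closed field is continuous cohomology \cite{Ja1}.

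With each odd prime $p$ we choose an isomorphism $\iota:\C\simeq\bar\Q_p$ and use it to transport coefficients. It defines a valuation $\ord_p$ on $\C$, and a place $v$ of each number field, with inertia group $I_v$. We write $\epsilon=\omega\langle\epsilon\rangle$ for the cyclotomic character and its decomposition along $\Z_p^\times=\mu_{p-1}\times(1+p\Z_p)$, and $[a]$ for the Teichm\"uller lift of $a$.

We shall use the following theorem of Faltings \cite{Fal}. For abelian varieties $A,A'$ over a number field, a linear map $H^1(\bar A,\Q_p)\to H^1(\bar A',\Q_p)$ that commutes with an open subgroup of the Galois group is a $\Q_p$-linear combination of maps induced by homomorphisms $\bar A'\to\bar A$.

\subsection{Abel--Jacobi maps}
For a $p$-adic representation $V$ of $G_k$, put $\cJ(V)=\varinjlim H^1(k',V)$, where $k'$ runs over the finite extensions of $k$. The transition maps are injective. For a variety $Y$ over $k$, the \'etale Abel--Jacobi map
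$$\AJ:\CH^i(\bar Y)_{\hom}\otimes\Q_p\lra\cJ\big(H^{2i-1}(\bar Y,\Q_p(i))\big)$$
is obtained from the continuous cycle class by the Hochschild--Serre spectral sequence \cite[\S9]{Ja2}. It commutes with $G_k$ and with correspondences.

Let $N\subset H^{2i-1}(Y(\C),\Q)$ be the sum of the images of the groups $H^1$ of curves under correspondences over $\bar\Q$. It involves only the Hodge types $(i,i-1)$ and $(i-1,i)$. Put $V_Y=(H^{2i-1}(Y(\C),\Q)/N)\otimes\Q_p(i)$.

\begin{lemma}\label{lem:griff}
The map $\AJ$ induces a $G_k$-equivariant map $\Griff^i(\bar Y)\otimes\Q_p\to\cJ(V_Y)$. For any subrepresentation $V\subset V_Y$, the map $\cJ(V)\to\cJ(V_Y)$ is injective.
\end{lemma}

\begin{proof}
An algebraically trivial cycle is the image of a homologically trivial divisor on a curve, which gives the first assertion. The quotient $V_Y/V$ is pure of weight $-1$, so no open subgroup of $G_k$ fixes a non-zero vector in it. This gives the second.
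\end{proof}

\subsection{CM abelian varieties and Hecke characters}
Let $A$ be a CM abelian variety over $\bar\Q$. Fix a product of CM fields $E\subset\End(A)\otimes\Q$ of degree $2\dim A$. The $E$-stable lines in $H^1(A(\C),\bar\Q)$ will be called \emph{eigenlines}. They are permuted by $G_\Q$, acting on coefficients. Each eigenline $\ell$ has Hodge type $(1,0)$ or $(0,1)$, and its complex conjugate $\bar\ell$ has the other type.

Let $k$ be a Galois number field that contains the eigenvalues of $E$ and over which $A$ and the action of $E$ are defined. Suppose that $p$ splits completely in $k$ and that $A$ has good reduction above $p$. Then $\ell$ defines a line $\ell_p\subset H^1(\bar A,\Q_p)$, on which $G_k$ acts by a character $\chi_\ell$. By the theory of complex multiplication \cite[\S7]{ST}, we have $\chi_\ell\chi_{\bar\ell}=\epsilon^{-1}$. Moreover, on the inertia group at the place induced by $\iota\circ\gamma^{-1}$, for $\gamma\in G_\Q$,
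\begin{equation}\label{eq:inertia}
\chi_\ell=\epsilon^{-1}\ \text{ if $\gamma\ell$ has type $(1,0)$},\qquad \chi_\ell=1\ \text{ otherwise}.
\end{equation}

\begin{definition}
A \emph{product line} on a product $A_1\times A_2\times A_3$ of CM abelian varieties is a line $\ell_1\otimes\ell_2\otimes\ell_3$ in $H^3$, where $\ell_j$ is an eigenline of $A_j$. It is \emph{mixed} if its $G_\Q$-orbit contains a line of Hodge type $(3,0)$ and a line of Hodge type $(2,1)$.
\end{definition}

Let $K$ be a Galois CM field with complex conjugation $c$ and real subfield $F\neq\Q$. Let $\tau$ be the real place $F\subset\mathbf R$. Extend each real place $\sigma$ of $F$ to an embedding of $K$, extending $\tau$ by the inclusion. A unitary Hecke character $\psi$ of $K$ has \emph{infinity type} $n=(n_\sigma)$ if $\psi_\sigma(z)=(z/|z|)^{n_\sigma}$ for all $\sigma$. Every vector of integers is an infinity type.

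If all $n_\sigma$ are odd, then $\psi$ induces a cuspidal representation $\pi(\psi)$ of $\GL_2(\A_F)$. Its component at $\sigma$ is the discrete series $D_{|n_\sigma|+1}$ of weight $|n_\sigma|+1$ with trivial central character. In this case let $\hat\psi$ be the $p$-adic character of $G_K$ that sends the geometric Frobenius at almost every prime $\mathfrak L$ to $\mathrm N\mathfrak L^{1/2}\psi(\mathfrak L)^{\pm1}$. The sign is dictated by the normalisation of canonical models in \S\ref{subsec:shimura}, and plays no role.

Suppose that $p$ splits completely in $K$. Let $\p=\PP\bar\PP$ be the prime of $F$ below $v$, labelled so that $\bar\PP$ lies below $v$. Evaluating $\psi$ on generators of powers of prime ideals shows that its components at primes not above $p$ take $p$-adic unit values, and that
\begin{equation}\label{eq:slopes}
\ord_p\psi_\PP(p)=n_\tau/2,\qquad \ord_p\psi_{\bar\PP}(p)=-n_\tau/2.
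\end{equation}
At a place above $p$ where $\psi$ is unramified, $\hat\psi$ is a power of $\epsilon$ on inertia. If $\psi$ is unramified above $\p$, the restrictions of $\hat\psi$ and $\hat\psi^c$ to $I_v$ are the two characters $\epsilon^{(-1\pm n_\tau)/2}$.

\subsection{Shimura curves}\label{subsec:shimura}
Let $B$ be a quaternion algebra over $F$ that is split at $\tau$ and ramified at the other real places. Let $U=\prod U_{\mathfrak l}$ be a compact open subgroup of $\hat B^\times$, small enough that there are no elliptic points. The Shimura curve $X$ over $F$ is projective, and
$$X(\C)=B^\times\backslash(\C-\mathbf R)\times\hat B^\times/U.$$
An automorphic representation $\pi$ of $B^\times$ has \emph{weight} $2j$ if $\pi_\tau=D_{2j}$ and its other archimedean components are trivial. We use the same symbol for a representation and its Jacquet--Langlands transfers. Then $H^0(X_\C,\Omega^{\otimes j})=\bigoplus\pi_f^U$, summed over $\pi$ of weight $2j$.

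By Matsushima's formula, $H^1(X(\C),\C)$ is the sum of two copies of $\pi_f^U$ for each $\pi$ of weight two. The same holds in weight four for the local system attached to the adjoint representation at $\tau$. If $\pi(\psi)$ has weight two, the $\pi(\psi)$-part of $H^1(\bar X,\bar\Q_p)$ is a direct sum of copies of $\mathrm{Ind}_K^F\hat\psi$ \cite{Ca2}.

\begin{lemma}\label{lem:types}
Let $\ell$ be an eigenline of $A$ of type $(1,0)$, spanned by an invariant differential $\alpha$. Assume that $K$ contains the eigenvalues of $E$. There is an infinity type $n(\ell)$, with entries $\pm1$ and entry $1$ at $\tau$, such that every $\psi$ of infinity type $n(\ell)$ has the following properties.
\begin{enumerate}
\item For every $p$ and $\iota$ as above, the unordered pairs $\{\hat\psi,\hat\psi^c\}$ and $\{\chi_\ell,\chi_{\bar\ell}\}$ agree on an open subgroup of $G_k$.
\item The $\pi(\psi)$-part of $H^0(X_\C,\Omega^1)$ lies in the span of the forms $f^*\alpha$, where $f$ runs over the morphisms $\bar X\to A$.
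\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k\supset K$. The characters $\chi_\ell$ are the $p$-adic avatars of a single algebraic Hecke character of $k$. Its infinity type is induced from a CM type of $K$, because $K$ contains the reflex field. Algebraic Hecke characters with the same infinity type differ by a character of finite order. This gives (1), after replacing $\psi$ by $\psi^c$ if necessary to make the entry at $\tau$ positive.

By (1) and Faltings' theorem, the $\pi(\psi)$-part of $H^1(X(\C),\C)$ lies in the span of the lines $f^*\ell$ and $f^*\bar\ell$. Taking components of type $(1,0)$ gives (2).
\end{proof}

\section{Products of CM forms}\label{sec:products}

Fix CM abelian varieties $A_1,A_2,A_3$ and eigenlines $\ell_1,\ell_2,\ell_3$ of type $(1,0)$, spanned by differentials $\alpha_1,\alpha_2,\alpha_3$. Choose $K$ containing the eigenvalues of the three algebras $E_j$. Let $n^*$ be obtained from $n(\ell_3)$ by changing the entry at $\tau$ from $1$ to $3$.

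Choose a character $\psi_3$ of infinity type $n^*$, and a prime $\mathfrak q$ of $F$ that is inert in $K$ and at which $\psi_3$ is unramified. Twist $\psi_3$ by a ring class character whose component at $\mathfrak q$ has order greater than $2$. Then $\pi_3=\pi(\psi_3)$ is supercuspidal at $\mathfrak q$.

\begin{lemma}\label{lem:toric}
Let $n$ be a vector with entries in $\{0,\pm2\}$. There is a Hecke character $\chi$ of infinity type $n$, whose restriction to $\A_F^\times$ is inverse to the central character of $\pi_3$, such that $L(\frac12,\pi_{3,K}\otimes\chi)\ne0$.
\end{lemma}

\begin{proof}
Let $D$ be the quaternion algebra ramified at $\tau$, at the other real places $\sigma$ with $n_\sigma=0$, at $\mathfrak q$ if parity requires it, and nowhere else. Then $K$ embeds in $D$ and $\pi_3$ transfers to $D^\times$. The transfer is three-dimensional at $\tau$, trivial at the other ramified real places, and $D_2$ at the split ones. It therefore contains a form $\phi\neq0$ on which $K_\infty^\times$ acts by the character of infinity type $-n$.

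Since $D^\times$ is dense in $D_\infty^\times$, the form $\phi$ does not vanish identically on the finite ad\`eles. After a translation by a finite ad\`ele we may assume that $\phi(1)\ne0$. The restriction of $\phi$ to $K^\times\backslash\A_K^\times$ is then non-zero, and this group is compact modulo $\A_F^\times$. Hence
$$\int_{K^\times\A_F^\times\backslash\A_K^\times}\phi(z)\chi(z)\,dz\ne0$$
for some $\chi$ with the prescribed restriction to $\A_F^\times$, necessarily of infinity type $n$. By Waldspurger's theorem \cite{Wa}, \cite[Ch.~1]{YZZ}, a non-zero toric period forces $L(\frac12,\pi_{3,K}\otimes\chi)\ne0$.
\end{proof}

\begin{lemma}\label{lem:root}
A Hecke character $\chi$ of infinity type $2n$ that is trivial on $\A_F^\times$ has the form $\psi/\psi^c$ with $\psi$ of infinity type $n$.
\end{lemma}

\begin{proof}
We may assume that $n=0$. Let $\A^1$ and $K^1$ be the groups of elements of relative norm one in $\A_{K,f}^\times$ and $K^\times$. By Hilbert's Theorem 90, $\chi(z)=\chi_1(z/z^c)$ for a character $\chi_1$ of $\A^1/K^1$. Choose a compact open $V\subset\A_{K,f}^\times$ such that $\chi_1$ is trivial on $V\cap\A^1$.

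By Chevalley's theorem on congruence subgroups of units, there is an open $V'\subset V$ such that each element of $F^\times\cap\mathrm N(V')$ is the square of an element of $F^\times\cap V$. Let $z=ab\in\A^1$ with $a\in K^\times$ and $b\in V'$. Then $\mathrm N(a)=u^2$ with $u\in F^\times\cap V$, and $z=(a/u)(ub)$ is killed by $\chi_1$. So $\chi_1$ extends to a character $\psi$ of the finite group $\A_{K,f}^\times/K^\times V'$.
\end{proof}

\begin{theorem}\label{thm:product}
There exist a Shimura curve $X$ over $F$, morphisms $f_j:\bar X\to A_j$ for $j=1,2$, and a character $\psi$ of infinity type $n^*$, with the following property. If $\eta_j=f_j^*\alpha_j$, then $\eta_1\eta_2\in H^0(\bar X,\Omega^{\otimes2})$ has a non-zero $\pi(\psi)$-component.
\end{theorem}

\begin{proof}
Lemma \ref{lem:toric} gives characters $\chi$ and $\chi'$ of infinity types $n(\ell_1)+n(\ell_2)$ and $n(\ell_1)-n(\ell_2)$. By Lemma \ref{lem:root}, $\chi/\chi'=\psi_2/\psi_2^c$ with $\psi_2$ of infinity type $n(\ell_2)$. Then $\psi_1=\chi/\psi_2$ has infinity type $n(\ell_1)$, and $\psi_1\psi_2=\chi$, $\psi_1\psi_2^c=\chi'$. Put $\pi_j=\pi(\psi_j)$. The central characters of $\pi_1,\pi_2,\pi_3$ have trivial product, and
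$$L(\tfrac12,\pi_1\times\pi_2\times\pi_3)=L(\tfrac12,\pi_{3,K}\otimes\chi)\,L(\tfrac12,\pi_{3,K}\otimes\chi')\ne0.$$
By the theorem of Harris and Kudla \cite{HK}, this non-vanishing implies that there are a quaternion algebra $B$ over $F$ and forms $\phi_j\in\pi_j$ on $B^\times$ with
\begin{equation}\label{eq:period}
\int_{B^\times\A_F^\times\backslash B_\A^\times}\phi_1\phi_2\phi_3\ne0.
\end{equation}

We determine $B$ at infinity. As an $\mathfrak{sl}_2$-module, $D_a=D_a^+\oplus D_a^-$, and $D_a^\pm\otimes D_b^\pm=\bigoplus_{j\ge0}D^\pm_{a+b+2j}$. Thus $D_2^{\otimes3}$ has no invariant functional, and $B$ is ramified at every real $\sigma\ne\tau$. If $B$ were ramified at $\tau$, the three representations there would have dimensions $1,1,3$, which also excludes an invariant functional. So $B$ is split at $\tau$.

The same decomposition shows that an invariant functional on $D_2\otimes D_2\otimes D_4$ is supported on $D_2^\pm\otimes D_2^\pm\otimes D_4^\mp$ and is determined by its values on the extreme weight vectors. An element of negative determinant exchanges the signs. We may therefore assume in \eqref{eq:period} that $\phi_1,\phi_2$ are holomorphic of weight two and that $\bar\phi_3$ is holomorphic of weight four. The form $\bar\phi_3$ lies in $\pi(\psi)$ for $\psi=\bar\psi_3^c$, which has infinity type $n^*$.

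Choose $U$ fixing the three forms. By \eqref{eq:period}, the product $\phi_1\phi_2$ is not orthogonal to $\bar\phi_3$, so it has a non-zero $\pi(\psi)$-component. By Lemma \ref{lem:types}, it is a linear combination of products $f_1^*\alpha_1\cdot f_2^*\alpha_2$. One of these has the required property.
\end{proof}

\section{Twisted diagonal classes}\label{sec:classes}

\subsection{The choice of the prime}\label{subsec:prime}
Fix data as in Theorem \ref{thm:product} and put $\pi=\pi(\psi)$. Choose a base point on each component of $\bar X$, and translate $f_1,f_2$ on each component so that they vanish at the base points.

Let $k\supset K$ be a Galois number field over which the $A_j$, their endomorphisms, the $\alpha_j$, the $f_j$ and the base points are defined. We also require $k$ to contain the Hecke eigenvalues on $H^0(\bar X,\Omega^{\otimes2})$. By strong multiplicity one, some $k$-linear combination $t$ of Hecke operators at good primes acts on this space as the projector onto the $\pi$-part. Thus $t(\eta_1\eta_2)\ne0$.

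Let $p$ be a prime that splits completely in $k$. After discarding finitely many $p$, we may assume the following.
\begin{itemize}
\item We have $p\ge5$, and $p$ does not divide the class number of $K$. Above $p$, the algebra $B$ and the character $\psi$ are unramified and $U$ is maximal.
\item The varieties $X$ and $A_j$ have good reduction above $p$, and the orders $E_j\cap\End(A_j)$ are maximal at $p$. The forms $\alpha_1$, $\alpha_2$ and $t(\eta_1\eta_2)$ are integral at $v$, with non-zero reduction.
\item The coefficients of $t$ are integral at $v$. The Hecke correspondences in $t$ are prime to $p$, and extend to finite \'etale correspondences on the smooth model $\cX$ of $X$ over the strict henselisation $R$ of $\Z_p$.
\end{itemize}
Identify $B_\p$ with $M_2(\Q_p)$ so that $U_\p=\GL_2(\Z_p)$.

\subsection{A cycle of level $\p$}
To a point $[z,g]$ of $X(\C)$ attach the lattice $\Lambda=g_\p\Z_p^2$. This gives a finite \'etale cover of $X$ whose fibre is the set of lines in $\Lambda/p\Lambda$, and a lisse sheaf $\cV$ of trace zero endomorphisms of $\Lambda$. Both are defined over $F$. Put $\bar\cV=\cV/p$.

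We use four Shimura curves over $X$, which classify the following structures on $\Lambda/p\Lambda$:
\begin{itemize}
\item $X_0$, a line $C$;
\item $X_1$, a non-zero nilpotent endomorphism;
\item $X_{\rm sp}$, an ordered pair of distinct lines;
\item $X(\p)$, an ordered triple of distinct lines.
\end{itemize}
There are two maps $\pr,s:X_0\to X$. The first forgets $C$. The second replaces $\Lambda$ by the lattice $\Lambda'\supset\Lambda$ with $p\Lambda'/p\Lambda=C$.

On $X_0$, let $\cN\subset\pr^*\bar\cV$ be the rank one subsheaf of endomorphisms that kill $C$ and have image in $C$. Let $\tilde\cN$ be its Teichm\"uller lift. It is a direct summand of the direct image of $\Z_p$ under the cyclic cover $X_1\to X_0$ of degree $p-1$.

By strong approximation, the geometric monodromy group of $X(\p)\to X$ contains $\mathrm{PSL}_2(\F_p)$ on each component. As $p\ge5$, the sheaves $\bar\cV$ and $\cN$ have geometric cohomology only in degree one. Consequently $H^1(\bar X,\cV)$ and
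$$\HH:=H^1(\bar X_0,\tilde\cN)$$
are free $\Z_p$-modules, with reductions $H^1(\bar X,\bar\cV)$ and $H^1(\bar X_0,\cN)$. For all these sheaves, the Hochschild--Serre spectral sequence identifies $H^2$ over $k$ with the first Galois cohomology group of the geometric $H^1$.

Given distinct lines $C_1,C_2,C_3$, let $P_j$ be the projection onto $C_3$ along $C_j$, for $j=1,2$. Then $\nu=P_1-P_2$ is a non-zero nilpotent endomorphism with image $C_3$. Put $s_1=s(C_1)$ and $s_2=s(C_2)$. Let $\Delta$ be the push-forward of the fundamental cycle under
$$(s_1,s_2,\nu):X(\p)\lra X\times X\times X_1.$$

\subsection{Galois cohomology classes}
For $j=1,2$ put $\xi_j=\chi_{\ell_j}^{-1}$, and put $\xi=\xi_1\xi_2$. The isogenies $[p^n]$ form a torsor over $A_j$ under its Tate module. Push this torsor out to the quotient $\Z_p(\xi_j)$ dual to $\ell_{j,p}$, and pull it back by $f_j$. The result is a class
$$c_j\in H^1(X_k,\Z_p(\xi_j))$$
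that vanishes at the base points.

\begin{definition}
Let $s_3:X(\p)\to X_0$ be the map given by $C_3$, so that $[\nu]$ is a section of $s_3^*\tilde\cN$. Set
$$\kappa=s_{3*}\big(s_1^*c_1\cup s_2^*c_2\cdot[\nu]\big)\in H^2(X_{0,k},\tilde\cN(\xi))=H^1(k,\HH(\xi)).$$
\end{definition}

Consider the product line $\ell=\bar\ell_1\otimes\bar\ell_2\otimes\ell_3$ on $A=A_1\times A_2\times A_3$. Fix isomorphisms $\Q_p(\xi_j)\simeq\bar\ell_{j,p}(1)$.

\begin{proposition}\label{prop:algebraic}
Let $u:\HH\to\ell_{3,p}$ be a linear map that commutes with an open subgroup of $G_k$. Then $u(\kappa)\in\cJ(\ell_p(2))$ lies in $\AJ(\CH^2(\bar A)_{\hom}\otimes\Q_p)$.
\end{proposition}

\begin{proof}
Let $e_0$ be the K\"unneth projector onto $H^1(\bar X)$ defined by the base points. Let $e_1\in\Z_p[\Gal(X_1/X_0)]$ be the idempotent that cuts out $\HH$ from $H^*(\bar X_1,\Z_p)$. The correspondence $(e_0,e_0,e_1)$ kills $H^4$. Hence $\Delta^\circ=(e_0,e_0,e_1)\Delta$ is a $\Q_p$-linear combination of homologically trivial cycles.

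Cup product with $c_j$ defines a map $u_j:H^1(\bar X,\Q_p)\to\Q_p(\xi_j)(-1)=\bar\ell_{j,p}$. The projector $e_0$ is symmetric, and it fixes $c_j$ because $c_j$ vanishes at the base points. The projection formula therefore gives
$$(u_1\otimes u_2\otimes1)\AJ(\Delta^\circ)=\pm\kappa.$$
By Faltings' theorem, $u_1$, $u_2$ and $u\circ e_1$ are induced by $\Q_p$-linear combinations of divisors on $\bar X\times A_1$, $\bar X\times A_2$ and $\bar X_1\times A_3$. The product of these correspondences carries $\pm\Delta^\circ$ to the required cycle.
\end{proof}

\section{Weight four specialisation}\label{sec:weightfour}

The inclusion $\cN\subset\pr^*\bar\cV$, followed by the trace, defines
$$\lambda:\HH/p\lra H^1(\bar X,\bar\cV).$$
Put $w=\lambda(\kappa\bmod p)\in H^2(X_k,\bar\cV(\xi))$. On $X_{\rm sp}$, let $h$ be the section of $\bar\cV$ that acts as $1$ on $C_1$ and as $-1$ on $C_2$.

\begin{lemma}\label{lem:w}
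We have $w=\Tr_{X_{\rm sp}/X}(s_1^*c_1\cup s_2^*c_2\cdot h)$.
\end{lemma}

\begin{proof}
It suffices to show that the sum of $\nu$ over all choices of $C_3$ is $h$. Let $y_j$ span $C_j$, and let $y_1+by_2$ span $C_3$, with $b\in\F_p^\times$. Then $\nu(y_1)=-y_1-by_2$ and $\nu(y_2)=b^{-1}y_1+y_2$. Summing over $b$ gives $y_1$ and $-y_2$.
\end{proof}

The operator $\TT=p\cdot\pr_*s^*$ acts on $H^0(X,\Omega^{\otimes2})$. It also acts on $H^1(\bar X,\cV)$, since $p\,s^*\cV\subset\pr^*\cV$. On the $\pi$-part of either space it is multiplication by
\begin{equation}\label{eq:ap}
a_\p=p^{3/2}\big(\psi_\PP(p)^{-1}+\psi_{\bar\PP}(p)^{-1}\big),
\end{equation}
which is a $p$-adic unit by \eqref{eq:slopes}.

Trivialise $\cN$ at $[z,g]$ by $g_\p\mathsf ng_\p^{-1}$, where $\mathsf n=\smat0100$. This identifies $\HH$ with the part of $H^1(\bar X_1,\Z_p)$ on which the upper triangular Iwahori subgroup at $\p$ acts, by right translation, through $\smat abcd\mapsto[d/a]$. Let $\UU$ be the Hecke operator
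$$\UU=\sum_{j=0}^{p-1}\gamma_j,\qquad\gamma_j=\smat10{pj}1\smat{p^{-1}}001,$$
acting on $\HH$. The next lemma is a familiar step in the theory of Hida and of Ash--Stevens \cite{Hi,AS}.

\begin{lemma}\label{lem:UT}
There is a map $\rho:H^1(\bar X,\bar\cV)\to\HH/p$, commuting with $t$, such that $\lambda\rho=\TT$ and $\rho\lambda=\UU$.
\end{lemma}

\begin{proof}
If $a$ is an endomorphism of $\Lambda'$, then $pa$ maps $\Lambda$ into $p\Lambda'$ and $p\Lambda'$ into $p\Lambda$. So $a\mapsto pa$ defines a morphism $s^*\bar\cV\to\cN$. Let $\rho$ be $s^*$ followed by this morphism. Then $\lambda\rho=\TT$ by definition.

The composite $\rho\lambda$ is a sum over the lines $C'\subset\Lambda'/p\Lambda'$. For $C'=\Lambda/p\Lambda'$, the map $a\mapsto pa$ vanishes on the nilpotents with image $C'$. The other $p$ lines correspond to the points $[z,g\gamma_j]$, and $p\,\gamma_j\mathsf n\gamma_j^{-1}\equiv\mathsf n\pmod p$. Hence $\rho\lambda=\UU$.
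\end{proof}

Let $e=\lim(t\UU)^{n!}$, an idempotent acting on $\HH$, and put $\MM=e\HH$.

\begin{theorem}\label{thm:ordinary}
We have $\lambda e=t\lambda$, and $\lambda$ is injective on $\MM/p$. Moreover $\MM=\MM_\theta\oplus\MM_{\theta^c}$, where $G_k$ acts on the summands through characters $\theta$ and $\theta^c$ with the following properties.
\begin{enumerate}
\item On $I_v$ we have $\theta=\epsilon^{-1}\omega^{-1}$ and $\theta^c=\omega$.
\item The character $\varepsilon=\theta\chi_{\ell_3}^{-1}$ has finite order. It equals $\omega^{-1}$ on $I_v$, and it is unramified at the places above $p$ that do not divide $\p$.
\end{enumerate}
\end{theorem}

\begin{proof}
On $H^1(\bar X,\cV)$ the operator $t$ is the projector onto the $\pi$-part, where $\TT$ acts by the unit $a_\p$. Lemma \ref{lem:UT} gives $\lambda\UU=\TT\lambda$, and hence $\lambda e=t\lambda$. Since $\rho\lambda=\UU$ is invertible on $\MM/p$, the map $\lambda$ is injective there. In particular
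\begin{equation}\label{eq:rank}
\operatorname{rank}\MM\le2\dim\pi_f^U.
\end{equation}
We now exhibit a CM representation that accounts for all of this rank.

There is a unique continuous character $\hat\varphi:\A_{K,f}^\times/K^\times\A_{F,f}^\times\to1+p\Z_p$ with $\hat\varphi(x)=\langle x_\PP/x_{\bar\PP}\rangle$ for $x\in\hat\cO_K^\times$. Indeed, if such an $x$ lies in $K^\times\A_{F,f}^\times$, then $x/x^c$ is a root of unity in $K$; and $p$ is prime to the class number. The formula
$$\varphi(x)=\iota^{-1}\big(\hat\varphi(x_f)\,x_{\bar\PP}/x_\PP\big)\cdot\bar x_\tau/x_\tau$$
defines a unitary Hecke character, unramified outside $\p$. The character $\psi'=\psi\varphi$ has infinity type $n(\ell_3)$. On $\Z_p^\times$ we have $\psi'_\PP(x)=[x]^{-1}$ and $\psi'_{\bar\PP}(x)=[x]$. Put $\pi'=\pi(\psi')$.

Let $\mathfrak l\ne\p$ be a prime of $F$. If $\mathfrak l$ does not split in $K$, then $\varphi_{\mathfrak l}$ has order at most two and values in $1+p\Z_p$. So it is trivial, and $\pi'_{\mathfrak l}=\pi_{\mathfrak l}$. If $\mathfrak l$ splits, then $\pi_{\mathfrak l}$ and $\pi'_{\mathfrak l}$ are irreducible principal series whose inducing characters differ by unramified twists, and $B_{\mathfrak l}$ is split. In both cases the spaces of $U_{\mathfrak l}$-invariants have the same dimension. In particular $\pi'$ transfers to a weight two representation of $B^\times$. Since $\varphi\equiv1$ modulo $p$ at primes away from $p$, the operator $t$ acts on $\pi'$ by a scalar congruent to $1$.

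At $\p$, the representation $\pi'_\p$ is the principal series attached to $(\psi'_\PP,\psi'_{\bar\PP})$. Its invariants under the pro-$p$ Iwahori subgroup map isomorphically onto its Jacquet module for the lower unipotent subgroup. The diagonal torus acts on this module through
$$|d/a|^{1/2}\psi'_\PP(a)\psi'_{\bar\PP}(d)\qquad\text{and}\qquad|d/a|^{1/2}\psi'_{\bar\PP}(a)\psi'_\PP(d).$$
Only the first restricts to $[d/a]$ on units. So the $[d/a]$-eigenspace of the Iwahori subgroup is a line. On it $\UU$ acts by $p^{1/2}\psi'_\PP(p)^{-1}$, which is a unit by \eqref{eq:slopes}.

Thus $\pi'$ contributes a space of dimension $2\dim\pi_f^U$ to $\MM\otimes\bar\Q_p$. By \eqref{eq:rank} nothing else contributes, and $G_k$ acts on $\MM\otimes\bar\Q_p$ through $\hat\psi'$ and $\hat\psi'^c$.

On $I_v$, the characters $\hat\psi$ and $\hat\psi^c$ are $\epsilon$ and $\epsilon^{-2}$ in some order. Passing to $\psi'$ multiplies them by $\hat\varphi^{\pm1}$ and $\hat\varphi^{\mp1}$, which restrict to $\langle\epsilon\rangle$ and $\langle\epsilon\rangle^{-1}$ in some order. As $n(\ell_3)$ has entry $1$ at $\tau$, the results must be $\omega$ and $\epsilon^{-1}\omega^{-1}$. Let $\theta$ be the character that gives the latter. Since $\omega\ne\omega^{-2}$, the characters $\theta$ and $\theta^c$ are distinct modulo $p$, and $\MM$ splits as claimed.

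By Lemma \ref{lem:types} and \eqref{eq:inertia}, the character $\varepsilon$ has finite order and equals $\omega^{-1}$ on $I_v$. At a place above $p$ not dividing $\p$, both $\theta$ and $\chi_{\ell_3}$ are powers of $\epsilon$ on inertia. So $\varepsilon$ is unramified there.
\end{proof}

\section{The reciprocity law}\label{sec:reciprocity}

\subsection{A regulator modulo $p$}
Choose a generic point of the special fibre of $\cX$ at which $t(\eta_1\eta_2)$ does not vanish. Let $\cO$ be the strict henselisation of $\cX$ at this point, with fraction field $\cK$ and residue field $\cF$. Then $p$ is a uniformiser, $\cF$ is separably closed, and $[\cF:\cF^p]=p$.

Fix a primitive $p$-th root of unity $\zeta$. Put $\varpi=\zeta-1$, $\cL=\cK(\zeta)$ and $G=\Gal(\cL/\cK)$. Write $k_2(\cL)=K_2(\cL)/p$. For $m\ge1$, let $\Fil^m\subset k_2(\cL)$ be generated by the symbols $\{1+\varpi^mb,y\}$ with $b\in\cO_\cL$ and $y\in\cL^\times$. Bloch and Kato \cite[\S\S1, 4, 5]{BK} prove the following.
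\begin{itemize}
\item The Galois symbol $k_2(\cL)\to H^2(\cL,\F_p(2))$ is an isomorphism, and $\Fil^p=0$.
\item The quotient $k_2(\cL)/\Fil^1$ is $k_2(\cF)\oplus\cF^\times/\cF^{\times p}$.
\item For $0<m<p$, the rule $\bar b\,\dlog\bar y\mapsto\{1+\varpi^mb,y\}$, with $y$ a unit, is an isomorphism $\Omega^1_\cF\simeq\Fil^m/\Fil^{m+1}$.
\end{itemize}
The group $G$ acts on the $m$-th graded piece through $\omega^m$, for $0\le m<p$. So the $\omega$-eigenspace of $k_2(\cL)$ maps isomorphically onto $\Fil^1/\Fil^2$. Projecting to this eigenspace defines
$$\delta:H^2(\cL,\F_p(2))\lra\Omega^1_\cF,\qquad\delta\{1+\varpi b,y\}=\bar b\,\dlog\bar y\quad\text{for units $y$}.$$
The map $\delta$ kills $\Fil^2$ and the $G$-invariants.

By a \emph{generic point} we mean an $R$-morphism $x:\Spec\cO\to\cX$ that identifies $\cO$ with a strict henselisation at a generic point of the special fibre. For $q\in\cO^\times$, let $V_q$ be the Galois module $\{y\in\bar\cK^\times:y^p\in q^\Z\}/q^\Z$. It has basis $\zeta,Q$, where $Q^p=q$.

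\begin{lemma}\label{lem:serretate}
For each generic point $x$ there is $q\in\cO^\times$, with $\dlog\bar q\ne0$, such that $x^*(\Lambda/p\Lambda)$ and $V_q$ are isomorphic as projective Galois representations.
\end{lemma}

\begin{proof}
Carayol \cite[\S\S1.4, 6]{Ca1} constructs a $p$-divisible group of height two and dimension one over the tower of smooth models of varying level away from $\p$. Its generic $p$-torsion is $\Lambda/p\Lambda$, and it is the universal deformation at each closed point of the special fibre. The tower is \'etale over the generic points of the special fibre of $\cX$, because automorphisms of a curve of genus at least two act faithfully on its good reduction. So $x$ lifts to the tower.

By universality the group is generically ordinary. Over $\cO$ its $p$-torsion is therefore an extension of $\Z/p$ by $\mu_p$, classified by some $q\in\cO^\times/\cO^{\times p}$. If $\bar q$ were a $p$-th power, this extension would split on an \'etale open of the special fibre. It does not split on the universal deformation at an ordinary point, since the Serre--Tate parameter $1+T$ is not a $p$-th power in $\bar\F_p[[T]]$.
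\end{proof}

Over $\cL$, define $r:x^*\bar\cV\to\F_p$ by letting $r(a)$ be the coordinate of $a(\zeta)$ along $Q$. Let $L=R[1/p](\zeta)$. By \eqref{eq:inertia} we have $\xi_j=\epsilon$ on $I_v$, and we fix identifications $\F_p(\xi_j)\simeq\mu_p$ over $R[1/p]$. For $y\in H^2(X_L,\bar\cV(2))$, or for a class over $k$ with values in $\bar\cV(\xi)$, put
$$\partial_xy=\delta(r(x^*y))\otimes\dlog\bar q\in(\Omega^1_\cF)^{\otimes2}.$$
Another choice in Lemma \ref{lem:serretate} replaces $(q,r)$ by $(q^b,b^{-1}r)$ for some $b\in\F_p^\times$, up to $p$-th powers. So $\partial_x$ depends only on $x$.

The correspondences in $t$ are \'etale over $\cX$ and preserve $\Lambda$, and $\cO$ is strictly henselian. Hence there are generic points $x_j$ and constants $b_j\in\Z_p$ such that
\begin{equation}\label{eq:hecke}
\partial_x\circ t=\sum_jb_j\,\partial_{x_j},\qquad x^*\circ t=\sum_jb_j\,x_j^*\quad\text{on quadratic differentials}.
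\end{equation}

\begin{lemma}\label{lem:kill}
The map $\partial_x\circ\lambda$ vanishes on $H^1(k,(\MM_{\theta^c}/p)(\xi))$.
\end{lemma}

\begin{proof}
Inertia at $v$ acts on $\lambda(\MM_{\theta^c}/p)$ through $\omega$. Since $H^0(\bar X,\bar\cV)=0$, a basis $y_j$ of this space lifts uniquely to $H^1(X_L,\bar\cV)$. The image of a class as in the statement restricts over $L$ to
$$\sum_jy_j\cup(\zeta\otimes z_j),\qquad z_j\in L^\times/L^{\times p}.$$
This class is $G$-invariant, so $G$ acts on each $z_j$ through $\omega^{-2}$. On $L^\times/L^{\times p}(1+\varpi^2\cO_L)$ it acts through $1$ and $\omega$ only. As $p\ge5$, we may take $z_j\in1+\varpi^2\cO_L$. Applying $r\circ x^*$ then gives an element of $\Fil^2$, which $\delta$ kills.
\end{proof}

\subsection{Computation of the regulator}
Fix $x$ and $q$, and put $\cO'=\cO[Q]$. This ring is of the same kind as $\cO$, with residue field $\cF'=\cF^{1/p}$. We write $\cK'$, $\cL'$, $\delta'$ for the corresponding objects. The module $\Omega^1_{\cO/R}$ is free on $\dlog q$, the module $\Omega^1_{\cO'/R}$ is free on $\dlog Q$, and $\dlog q=p\,\dlog Q$.

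For $g=\sum_{j=0}^{p-1}b_jQ^j$ with $b_j\in\cO$, put $\ct(g)=b_0$. Then $\Tr_{\cO'/\cO}(g)=p\ct(g)$. We use the same notation modulo $p$.

\begin{lemma}\label{lem:cor}
If $y\in k_2(\cL')$ and $\delta'y=g\,\dlog\bar Q$, then $\delta(\Cor_{\cL'/\cL}y)=\ct(g)\,\dlog\bar q$.
\end{lemma}

\begin{proof}
Corestriction commutes with $G$. So both sides vanish on the eigenspaces of $G$ other than the $\omega$-eigenspace, and in particular on $\Fil^2$. It remains to check the formula on generators of $\Fil^1/\Fil^2$, namely $y=\{1+\varpi bQ^j,Q\}$ with $b\in\cO^\times$ and $0\le j<p$.

If $j=0$, then $\Cor y=\{1+\varpi b,q\}$, as required. If $j\neq0$, the Steinberg relation gives $jy=-\{1+\varpi bQ^j,-\varpi b\}$. Then
$$j\Cor y=-\{1+\varpi^pb^pq^j,-\varpi b\}\in\Fil^p=0.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:reciprocity}
There is a constant $\beta\in\bar\F_p^\times$ such that, for every generic point $x$,
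$$\partial_xw=\beta\cdot x^*\TT(\eta_1\eta_2)\pmod p.$$
\end{theorem}

\begin{proof}
We first describe $c_j$ modulo $p$. Let $\mathcal A_j$ be the abelian scheme over $R$ extending $A_j$. The order in $E_j$ splits $\mathcal A_j[p]$ into group schemes of order $p$. The one dual to $\ell_j$ is $\mu_p$, because $\ell_j$ has type $(1,0)$. So the torsor defining $c_j$ modulo $p$ extends to a flat $\mu_p$-torsor over $\mathcal A_j$, given locally by extracting the $p$-th root of a unit $u$.

On the special fibre the forms $\dlog\bar u$ glue to an invariant differential. It is non-zero, since the total space of the torsor is an abelian variety and hence reduced. Endomorphisms act on it by the same character as on $\bar\alpha_j$. It is therefore $\beta_j\bar\alpha_j$ for some $\beta_j\in\bar\F_p^\times$.

The lines in $V_q$ are $C_\infty=\mu_p$ and $C_b=\langle\zeta^bQ\rangle$ for $b\in\F_p$. The line $C_\infty$ is defined over $\cK$, and the others are conjugate to $C_0$, which is defined over $\cK'$. By properness, the points $s(C_\infty)$ and $s(C_0)$ extend to morphisms $x_\infty:\Spec\cO\to\cX$ and $x':\Spec\cO'\to\cX$. For $j=1,2$ write
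$$x'^*\eta_j=g_j\,\dlog Q,\qquad g_j\in\cO'.$$
By the previous paragraph, $x'^*c_j$ modulo $p$ is the Kummer class of a unit $u_j\in\cO'^\times$ with $\dlog\bar u_j=\beta_j\bar g_j\,\dlog\bar Q$.

The right-hand side of the theorem is computed by
\begin{equation}\label{eq:rhs}
\begin{aligned}
x^*\TT(\eta_1\eta_2)&=p\,x_\infty^*(\eta_1\eta_2)+p\Tr_{\cO'/\cO}(g_1g_2)\,p^{-2}(\dlog q)^2\\
&\equiv\ct(g_1g_2)(\dlog q)^2\pmod p.
\end{aligned}
\end{equation}

For the left-hand side we use Lemma \ref{lem:w}. The fibre of $X_{\rm sp}$ over $\Spec\cL$ consists of the points $(C_\infty,C_0)$, $(C_0,C_\infty)$ and $(C_0,C_b)$ for $b\in\F_p^\times$, each with residue field $\cL'$. At the first two, $h$ preserves $C_\infty$, so $r(h)=0$. At $(C_0,C_b)$, the endomorphism $h$ fixes $Q$ and inverts $\zeta^bQ$, so $r(h)=-2/b$. Let $\sigma\in\Gal(\cL'/\cL)$ send $Q$ to $\zeta Q$. Then $C_b=\sigma^bC_0$, and
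$$r(x^*w)=\sum_{b\in\F_p^\times}-\frac2b\,\Cor_{\cL'/\cL}\{u_1,\sigma^bu_2\}.$$

Write $u_2=\sum_jz_jQ^j$ with $z_j\in\cO$. Then $\sigma^bu_2\equiv u_2+b\varpi\sum_jjz_jQ^j$ modulo $\varpi^2$. Since each $\bar z_j$ is a $p$-th power in $\cF'$, we also have $d\bar u_2=\sum_jj\bar z_j\bar Q^j\,\dlog\bar Q$. Hence
$$\sigma^bu_2/u_2\equiv1+b\varpi\beta_2g_2\pmod{\varpi^2}.$$
The symbol $\{u_1,u_2\}$ is $G$-invariant, and so
$$\delta'\{u_1,\sigma^bu_2\}=\delta'\{u_1,\sigma^bu_2/u_2\}=-b\,\beta_1\beta_2\,\bar g_1\bar g_2\,\dlog\bar Q.$$
Apply Lemma \ref{lem:cor} and sum over the $p-1$ values of $b$. This gives
$$\partial_xw=-2\beta_1\beta_2\ct(\bar g_1\bar g_2)(\dlog\bar q)^2.$$
Comparison with \eqref{eq:rhs} proves the theorem, with $\beta=-2\beta_1\beta_2$.
\end{proof}

\begin{cor}\label{cor:nonzero}
Let $\kappa_\theta\in H^1(k,\MM_\theta(\xi))$ be the projection of $\kappa$. Then $\kappa_\theta$ is non-zero modulo $p$. If $\ell=\bar\ell_1\otimes\bar\ell_2\otimes\ell_3$ is mixed, then $\kappa_\theta$ has infinite order.
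\end{cor}

\begin{proof}
Let $x$ be the generic point used to define $\cO$. By \eqref{eq:hecke}, Theorem \ref{thm:reciprocity} and \eqref{eq:ap},
$$\partial_x(tw)=\beta\,x^*t\TT(\eta_1\eta_2)=\beta a_\p\,x^*t(\eta_1\eta_2)\ne0\pmod p.$$
By Theorem \ref{thm:ordinary}, $tw=\lambda(\kappa_\theta)+\lambda(\kappa_{\theta^c})$. Lemma \ref{lem:kill} shows that $\partial_x$ kills the second term. So $\kappa_\theta$ is non-zero modulo $p$.

Suppose that $\gamma\ell$ has type $(3,0)$. Since $\ell$ has type $(1,2)$, the restriction of $\gamma$ to $K$ is neither $1$ nor $c$. The place $v'$ induced by $\iota\circ\gamma^{-1}$ therefore does not divide $\p$. We have
$$\theta\xi=\varepsilon\,\chi_{\bar\ell_1}\chi_{\bar\ell_2}\chi_{\ell_3}\,\epsilon^2.$$
By \eqref{eq:inertia} and Theorem \ref{thm:ordinary}, this character equals $\epsilon^{-1}$ on inertia at $v'$, so it is non-trivial modulo $p$. Hence $H^0(k,\MM_\theta(\xi)\otimes\Q_p/\Z_p)=0$, and $H^1(k,\MM_\theta(\xi))$ is torsion-free.
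\end{proof}

\section{Griffiths groups}\label{sec:griffiths}

\begin{theorem}\label{thm:main}
Let $A=A_1\times A_2\times A_3$ be a product of CM abelian varieties and let $Y$ be a variety, all over $\bar\Q$. Let $\Gamma$ be a correspondence inducing $\Gamma_*:H^3(A)(2)\to H^{2i-1}(Y)(i)$. Assume that $\Gamma_*\ell\ne0$ for some mixed product line $\ell$.

Then there is a number field $k$ of definition of $Y$ with the following property. For all but finitely many primes $p$ that split completely in $k$, the space $\Griff^i(Y)\otimes\Q_p$ contains a non-zero vector on which $G_k$ acts through a character ramified above $p$. In particular, $\Griff^i(Y)\otimes\Q$ is infinite-dimensional.
\end{theorem}

\begin{proof}
The map $\Gamma_*$ is defined on rational cohomology, so it is non-zero on every conjugate of $\ell$. One conjugate has type $(3,0)$, and its image is not contained in $N\otimes\bar\Q$. The same then holds for all conjugates.

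Replace $\ell$ by a conjugate of type $(1,2)$ and reorder the factors, so that $\ell=\bar\ell_1\otimes\bar\ell_2\otimes\ell_3$ with each $\ell_j$ of type $(1,0)$. Apply \S\S\ref{sec:products}--\ref{sec:reciprocity} to these lines, taking $k$ large enough that $Y$ and $\Gamma$ are defined over it. Let $p$ be as in \S\ref{subsec:prime}.

By Corollary \ref{cor:nonzero}, there is a linear map $u:\HH\to\MM_\theta\to\ell_{3,p}$ such that $u(\kappa)\ne0$ in $\cJ(\ell_p(2))$. The map $u$ commutes with the kernel of $\varepsilon$, and $G_k$ acts on $u(\kappa)$ through $\varepsilon^{-1}$. By Proposition \ref{prop:algebraic}, we have $u(\kappa)=\AJ(Z)$ for some $Z\in\CH^2(\bar A)_{\hom}\otimes\Q_p$.

The map $\Gamma_*$ embeds $\ell_p(2)$ in $V_Y$. By Lemma \ref{lem:griff}, the image of $\Gamma_*Z$ in $\cJ(V_Y)$ is a non-zero $\varepsilon^{-1}$-eigenvector. An open subgroup of $G_k$ fixes $\Gamma_*Z$, so we may project its class to the $\varepsilon^{-1}$-eigenspace of $\Griff^i(Y)\otimes\Q_p$. This projection is non-zero, and $\varepsilon$ is ramified at $v$ by Theorem \ref{thm:ordinary}.

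If $\Griff^i(Y)\otimes\Q$ were finite-dimensional, then $G_k$ would act on it through a finite quotient, ramified at only finitely many primes. This contradicts what we have just shown.
\end{proof}

\begin{cor}\label{cor:abelian}
Let $A$ be a CM abelian variety of dimension $g\ge3$ over $\bar\Q$ that is not isogenous to a power of an elliptic curve. Then $\Griff^i(A)\otimes\Q$ is infinite-dimensional for $2\le i\le g-1$.
\end{cor}

\begin{proof}
We claim that there are three distinct eigenlines of type $(1,0)$ whose tensor product is mixed. If not, each $\gamma\in G_\Q$ sends any three of them to lines of a common type, and so sends all $g$ of them to lines of a common type. Then $H^{1,0}(A)$ is defined over an imaginary quadratic field $K_0=\Q(\sqrt{-d})$. The operator acting by $\sqrt{-d}$ on $H^{1,0}$ and by $-\sqrt{-d}$ on $H^{0,1}$ is rational. It makes $H^1(A,\Q)$ a $K_0$-vector space in such a way that $A$ is isogenous to $(\C/\cO_{K_0})^g$. This was excluded, and the claim follows.

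Let $\Gamma$ be the pull-back along the diagonal $A\to A^3$, followed by intersection with the $(i-2)$-th power of an ample divisor. The wedge product of our three lines is non-zero. Since $i-2\le g-3$, the hard Lefschetz theorem shows that $\Gamma_*$ is non-zero on their tensor product. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:fermat}
Let $Y_m^n$ be the hypersurface $x_0^m+\dots+x_{n+1}^m=0$ over $\bar\Q$. If $m\ge5$, $m\ne6$ and $i\ge2$, then $\Griff^i(Y_m^{2i-1})\otimes\Q$ is infinite-dimensional.
\end{cor}

\begin{proof}
We use three facts from \cite{SK,Sh}.
\begin{itemize}
\item The space $H^3(Y_m^3,\bar\Q)$ is a sum of lines $V(a)$, indexed by the tuples $a=(a_0,\dots,a_4)$ of non-zero residues modulo $m$ with sum zero. The line $V(a)$ has Hodge type $(4-|a|,|a|-1)$, where $|a|$ is the sum of the fractional parts of the $a_j/m$. Its conjugates are the lines $V(ba)$ with $b\in(\Z/m)^\times$.
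\item There is a dominant rational map $(Y_m^1)^3\dashrightarrow Y_m^3$, and the Jacobian $J$ of $Y_m^1$ has complex multiplication.
\item For odd $n$, an algebraic correspondence embeds $H^n(Y_m^n)(-1)$ in $H^{n+2}(Y_m^{n+2})$.
\end{itemize}
By the third fact and Theorem \ref{thm:main}, it suffices to find a mixed product line on $J^3$ with non-zero image in $H^3(Y_m^3)$.

Take $a=(1,1,1,1,-4)$. Then $|a|=1$, so $V(a)$ has type $(3,0)$. Let $b$ be $(m-1)/2$, $m/2-1$ or $m/2-2$, according as $m$ is odd, divisible by $4$, or congruent to $2$ modulo $4$. Then $b$ is prime to $m$, and our hypothesis on $m$ gives $m/4<b<m/2$. So $|ba|=2$, and $V(ba)$ has type $(2,1)$.

The rational map gives a correspondence $\Gamma$ from $J^3$ to $Y_m^3$ under which the image of $H^{1,0}(J)^{\otimes3}$ is all of $H^{3,0}(Y_m^3)$. Choose a product line $\ell$ such that $\Gamma_*\ell$ has a non-zero component in $V(a)$. Then some conjugate of $\ell$ has an image with a non-zero component in $V(ba)$. Since $\Gamma_*$ preserves Hodge types, $\ell$ is mixed.
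\end{proof}

\begin{remark}\label{rem:limits}
The class detected by Theorem \ref{thm:reciprocity} lies in a line of Hodge type $(1,2)$. It gives information modulo algebraic equivalence only because that line has a conjugate of type $(3,0)$. For a power of a CM elliptic curve, and for Fermat hypersurfaces of degree $3$, $4$ or $6$, the CM field is imaginary quadratic and no line is mixed. We prove nothing in these cases. For the cube of the Fermat cubic curve, infinite rank is Schoen's theorem \cite{Sc2}.
\end{remark}

\end{document}
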